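\documentclass{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Fre{\u\i}man's theorem up to a constant factor]{Fre{\u\i}man's theorem and Fre{\u\i}man's volume conjecture up to constant factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

We prove two results about sets of integers with small sumset. The first determines the order of magnitude of the bound in Fre{\u\i}man's theorem. It is convenient to measure the sumset of a $k$-element set on the scale
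\begin{equation*}
\phi_k(\kappa):=\kappa k-\kappa(\kappa-1)/2,
\end{equation*}
which increases from the least possible value $2k-1$ to the greatest possible value $k(k+1)/2$ as the real parameter $\kappa$ goes from $2$ to $k$.

\begin{theorem}\label{thm.freiman}
Suppose that $A\subset\Z$ has $k$ elements and $|A+A|\leq\phi_k(\kappa)$, where $2\leq\kappa\leq k$. Then $A$ lies in a multidimensional arithmetic progression $P$ with
\begin{equation*}
\dim P\leq\kappa-1\textrm{ and }|P|=O(2^\kappa(k-\kappa+2)).
\end{equation*}
In particular, if $|A+A|\leq K|A|$ and $|A|\geq K^2$, then we may take
\begin{equation*}
\dim P\leq K-1+2K^2/|A|\textrm{ and }|P|=O(2^K|A|).
\end{equation*}
\end{theorem}

For every $k$ and $\kappa$ the bound on $|P|$ is best possible up to the absolute constant, and the bound on the dimension is best possible. Chang \cite{Cha} proved Fre{\u\i}man's theorem with $|P|\leq\exp(O(K^2\log^3K))|A|$, and Sanders \cite{San08} replaced $K^2$ by $K^{7/4}$. The quantity in the exponential was then reduced to $K^{1+o(1)}$ by Schoen \cite{Sch} and to $K\log^{O(1)}K$ by Sanders \cite{San12}. So far as we know, later progress (see, for example, \cite{Rag,PRS}) bears only on the logarithmic factors. For the analogous problem in $\mathbb{F}_2^n$ sharp bounds have been obtained by compressions \cite{GT09,Kon,EZ}.

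Our second result concerns a conjecture of Fre{\u\i}man \cite{Fre}. The \emph{dimension} of $A$ is the largest $d$ such that $A$ is Fre{\u\i}man isomorphic to a subset of $\Z^d$ lying in no hyperplane. Its \emph{volume} $\vol(A)$ is the least number of lattice points in the convex hull of such a copy. Thus when $d=1$ the volume is the length of the shortest ordinary arithmetic progression containing $A$. Fre{\u\i}man conjectured that among one-dimensional sets with $|A|=k$ and
\begin{equation*}
|A+A|=jk-\binom{j+1}{2}+b+2,\textrm{ where }2\leq j\leq k-1\textrm{ and }0\leq b\leq k-j-1,
\end{equation*}
the largest volume is $2^{j-2}(k-j+b+1)+1$, and gave examples attaining this value.

\begin{theorem}\label{thm.volume}
Suppose that $\delta>0$ and that $A\subset\Z$ has $k$ elements, dimension $d$ and $|A+A|\leq\phi_k(\kappa)$, where $2\leq\kappa\leq(1-\delta)k$. Then
\begin{equation*}
\vol(A)=O_\delta(d\,2^{\kappa-d}k).
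\end{equation*}
\end{theorem}

Taking $\kappa=j+1$, we see that Fre{\u\i}man's conjecture holds up to an absolute constant factor whenever $|A+A|\leq0.49|A|^2$, say. In the same range its extension to dimension $d$ by Fre{\u\i}man, Serra and Spiegel \cite{FSS} holds up to a factor $O(d)$. Known cases of the exact conjecture include $|A+A|\leq3k-3$, large sets with $|A+A|\leq(3+\epsilon)k$, chains, and unions of three intervals; see \cite{Jin,FS,FSS}. We do not prove the exact formula, and Theorem \ref{thm.volume} does not reach the range $\kappa=(1-o(1))k$. As in \cite{San08}, the progression in Theorem \ref{thm.freiman} need not be proper.

Both theorems rest on a covering result in which the number of translates is asymptotically sharp. We need it under a hypothesis on few translates, of the kind studied for Fre{\u\i}man's lemma in \cite{JM,CDM}. Call a $k$-element set $A$ \emph{$(\kappa,R)$-bounded} if $1\leq\kappa\leq k$ and
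\begin{equation*}
|A+X|\leq\phi_k(\kappa)\textrm{ for all }X\subset A\textrm{ with }|X|\leq R\kappa.
\end{equation*}

\begin{theorem}\label{thm.cover}
There are absolute constants $c\in(0,1/100)$ and $R\geq8$ with the following property. Suppose that $A\subset\Z^n$ is $(\kappa,R)$-bounded and $\kappa$ is sufficiently large. Then $A\subset X+P$, where $X\subset A$, $P$ is a centred progression, and
\begin{equation*}
|X|\leq\kappa+O(\kappa^{0.8}),\quad\dim P\leq\kappa^{1-c}\quad\textrm{and}\quad\size(P)\leq\exp(\kappa^{1-c})|A|.
\end{equation*}
\end{theorem}

A direct application of this would lose a factor $\exp(\kappa^{1-c})$. We avoid the loss by a dichotomy. Either the translates satisfy enough relations to give a saving which outweighs it, or $A$ can be cut into pieces and glued back together to form a set with a smaller value of $\kappa$.

There are six further sections. In \S\ref{sec.cells} we collect the tools we quote and describe how to cut a set. In \S\ref{sec.first} we find a crude covering, which is refined in \S\ref{sec.cover} to give Theorem \ref{thm.cover}. Theorem \ref{thm.freiman} is proved in \S\ref{sec.freiman}. In \S\ref{sec.det} we develop the gluing needed for volumes, and in \S\ref{sec.volume} we prove Theorem \ref{thm.volume}.

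\section{Progressions and cells}\label{sec.cells}

All our sets are finite subsets of some $\Z^n$, which we equip with a translation invariant total order. Fre{\u\i}man homomorphisms have order $2$. We shall often use the identities
\begin{equation}\label{eqn.phi}
\begin{gathered}
\phi_k(\kappa)-k=\phi_{k-1}(\kappa-1),\\
\phi_k(\kappa')-\phi_k(\kappa)=(\kappa'-\kappa)\left(k-\frac{\kappa+\kappa'-1}{2}\right).
\end{gathered}
\end{equation}

A \emph{progression} of dimension $p$ is the image of a box in $\Z^p$ under an affine map. Its \emph{size} is the number of points in the box, so $|P|\leq\size(P)$. It is \emph{centred} if it has the form $\{\sum_i\lambda_iv_i:|\lambda_i|\leq N_i\}$. The $h$-fold sumset $hP$ is a progression of the same dimension and of size at most $h^p\size(P)$. If $S=(s_1,\dots,s_l)$ is a finite sequence then we write $|S|:=l$ and
\begin{equation*}
\langle S\rangle:=\{\lambda_1s_1+\dots+\lambda_ls_l:\lambda_i\in\{-1,0,1\}\}.
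\end{equation*}

We use three standard facts. The Pl\"unnecke-Ruzsa estimates \cite[\S6.5]{TV} say that if $|A+A|\leq K|A|$ or $|A-A|\leq K|A|$, then $|lA-l'A|\leq K^{l+l'}|A|$. The Balog-Szemer\'edi-Gowers theorem \cite[\S2.5]{TV} is used in the following form. If $L\geq2$, the sets $B_1$ and $B_2$ have cardinalities in $[N/L,LN]$, and at least $N^2/L$ pairs in $B_1\times B_2$ have their sum in a given set of at most $N$ elements, then some $B\subset B_1$ has $|B|\geq L^{-O(1)}N$ and $|4B|\leq L^{O(1)}|B|$. Finally, the Shannon entropies of independent random variables satisfy the inequality of Kaimanovich and Vershik \cite{KV},
\begin{equation}\label{eqn.kv}
\Ent(U+Y+Y')+\Ent(Y)\leq\Ent(U+Y)+\Ent(Y+Y').
\end{equation}
We also quote two structure theorems. The first is a case of \cite[Theorem 1.1]{San12}. The second consists of Fre{\u\i}man's lemma and Chang's form of Fre{\u\i}man's theorem, as stated in \cite[\S1]{GT06}.

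\begin{proposition}\label{prop.sanders}
Suppose that $|A+A|\leq K|A|$, where $K\geq3$. Then $2A-2A$ contains a progression $Q$ with $\dim Q\leq\log^{O(1)}K$ and $|Q|=\size(Q)\geq\exp(-\log^{O(1)}K)|A|$.
\end{proposition}

\begin{proposition}\label{prop.chang}
Suppose that $A$ has $k\geq2$ elements, dimension $d$ and $|A+A|\leq Kk$. Then $|A+A|\geq\phi_k(d+1)$, and $A$ lies in a progression of dimension at most $d$ and size $O_K(k)$.
\end{proposition}

A set $C\subset A$ is \emph{free} if its indicator function is a Fre{\u\i}man homomorphism $A\rightarrow\Z$. (For lattice polytopes this is the notion of a Cayley decomposition; see \cite{HNP}.) A difference $g$ is \emph{popular} if $|A\cap(A+g)|>|A|/2$. A subset of $A$ is \emph{connected} if the graph joining those pairs of its elements whose difference is popular is connected. These notions, like boundedness, are invariant under Fre{\u\i}man isomorphisms.

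\begin{lemma}\label{lem.free}
A connected set which meets a free set $C$ is contained in $C$.
\end{lemma}
\begin{proof}
Suppose that $a\in C$ and $a+g\in A\setminus C$. If $b,b+g\in A$, then the equation $a+(b+g)=(a+g)+b$ forces $b\in C$ and $b+g\notin C$. There are at most $\min\{|C|,|A\setminus C|\}$ such $b$, so $g$ is not popular.
\end{proof}

Suppose that $A\subset\{x_1,\dots,x_m\}+P$, where $P$ is centred and the $x_i$ are distinct elements of $A$. We may then partition $A$ into \emph{$P$-cells} $A_1,\dots,A_m$ with $x_i\in A_i\subset x_i+P$. We identify cells with their indices. If $W$ is a set of cells we write $A(W)$ for their union and $\langle W\rangle$ for $\langle(x_i)_{i\in W}\rangle$. We call $(i,j;u,v)$ a \emph{relation} if $A_i+A_j$ meets $A_u+A_v$, in which case
\begin{equation}\label{eqn.relation}
x_i+x_j-x_u-x_v\in4P.
\end{equation}
The cell $i$ is \emph{isolated} if $x_i-x_v\notin4P$ for all $v\neq i$.

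To \emph{separate} a set $J$ of cells is to move each of them in a new direction: we send $a\in A$ to $(a,e_i)\in\Z^n\times\Z^J$ if $a\in A_i$ with $i\in J$, and to $(a,0)$ otherwise. The image of $X\subset A$ is denoted $X_J$. For $i\notin J$ put
\begin{equation*}
\F_i^J:=\{\{j,u\}:(i,j;u,v)\textrm{ is a relation with }i\notin\{u,v\}\textrm{ and }j,u,v\notin J\}.
\end{equation*}
A \emph{transversal} of a family is a set meeting each of its members. Small transversals make separation cheap.

\begin{lemma}\label{lem.separation}
Suppose that $i\notin J$ is isolated, and $W$ is a transversal of $\F_i^J$ containing $i$. Then for all $X\subset A$ we have
\begin{equation*}
|A_{J\cup\{i\}}+X_{J\cup\{i\}}|\leq|A_J+X_J|+|A(W)||X\cap A(W)|.
\end{equation*}
\end{lemma}
\begin{proof}
The preimages of $z\in A_J+X_J$ correspond to the possible numbers of summands from $A_i$ in a representation of $z$. The numbers $1$ and $2$ cannot both occur, since $i$ is isolated. So $z$ has at most two preimages, and if it has two then their representations give a relation $(i,j;u,v)$ with $i\notin\{u,v\}$. A cell of $J$ in this relation would appear on both sides, which by (\ref{eqn.relation}) contradicts the isolation of $i$. Hence $\{j,u\},\{j,v\}\in\F_i^J$, and so $i,j\in W$ or $u,v\in W$. In either case $z\in A(W)_J+(X\cap A(W))_J$.
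\end{proof}

\section{A first covering}\label{sec.first}

In this section we prove a version of Theorem \ref{thm.cover} with too many translates. Let $\theta>0$ be a small absolute constant, let $\eta>0$ be small in terms of $\theta$, and put $R:=2/\eta$. The implied constants in this section are independent of $\theta$ and $\eta$, provided that $\kappa$ is large in terms of them.

\begin{proposition}\label{prop.first}
Suppose that $A$ is $(\kappa,R)$-bounded, $|A|=k$ and $\kappa$ is large. Then $A\subset X+P$, where $X\subset A$ has $|X|\leq\kappa^{1.04}$, and $P$ is centred with $\dim P\leq\kappa^{1-\theta/8}$ and $\size(P)\leq\exp(\kappa^{1-\theta/8})k$.
\end{proposition}

Choose translates $a+A$, with $a\in A$, for as long as each contributes at least $\eta k$ new elements to their union $Z$. By boundedness this stops after at most $\kappa/\eta$ steps, and then
\begin{equation}\label{eqn.Z}
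|Z|\leq\kappa k\textrm{ and }|(a+A)\setminus Z|<\eta k\textrm{ for all }a\in A.
\end{equation}
Every element of $A-A$ is therefore a difference of two elements of $Z$ in at least $k/2$ ways. Thus, whether or not $\kappa$ is large,
\begin{equation}\label{eqn.diff}
|A-A|\leq2\kappa^2k.
\end{equation}
It follows that $2A$, $4A$ and $3A-2A$ have at most $\kappa^{O(1)}k$ elements. Let $Q$ be given by Proposition \ref{prop.sanders} and put $Q':=Q-Q$. This is a centred progression of dimension $\log^{O(1)}\kappa$ and size at most $\exp(\log^{O(1)}\kappa)k$.

Write $h_t(B)$ for the entropy of a sum of $t$ independent uniform elements of $B$. The next lemma is an entropic variant of Chang's covering argument \cite{Cha}.

\begin{lemma}\label{lem.entropy}
Suppose that $B\subset A$, $1\leq L\leq\kappa$ and $h_4(B)-h_1(B)\leq3\log L$. Then there is a sequence $S$ with $|S|\leq L\log^{O(1)}\kappa$ and $|B\cap(Q'+\langle S\rangle)|\gg|B|/\log\kappa$.
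\end{lemma}
\begin{proof}
Put $s:=\lceil e^2L\rceil$ and $t:=4+\lceil\log(|3A-2A|/|Q|)\rceil$. Take independent random variables as follows: $U$ uniform on $Q$; an array $\mathbf{Y}=(Y_{i,j})_{i\leq t,j\leq s}$ of uniform elements of $B$; and $J_1,\dots,J_t$ uniform on $\{1,\dots,s\}$. Let $U_i:=U+\sum_{l\leq i}Y_{l,J_l}$. By (\ref{eqn.kv}) the sequence $h_t(B)$ is concave, and
\begin{align*}
\Ent(U_t|\mathbf{Y})\leq\Ent(U_t)&\leq\Ent(U_1)+h_t(B)-h_1(B)\\
&\leq\log|3A-2A|+t\log L\leq\Ent(U_0|\mathbf{Y})+t(\log s-1).
\end{align*}
Since $\Ent(U_i|\mathbf{Y})-\Ent(U_{i-1}|\mathbf{Y})=\log s-\Ent(J_i|U_i,\mathbf{Y})$, some $i$ has $\Ent(J_i|U_i,\mathbf{Y})\geq1$.

Given $\mathbf{Y}$, let $V$ be the support of $U_{i-1}$, and call $j$ crowded if $Y_{i,j}+V$ meets $Y_{i,j'}+V$ for some $j'\neq j$. If $J_i$ is not crowded then it is the only index consistent with $U_i$ and $\mathbf{Y}$. Hence $J_i$ is crowded with probability at least $1/\log s$, and by symmetry so is the index $1$. But if $1$ is crowded then $Y_{i,1}\in Q'+\langle S\rangle$, where $S$ lists the other entries of $\mathbf{Y}$. Fixing a suitable value of $S$ gives the result.
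\end{proof}

To apply this we show that either sums grow slowly or some fibre has small doubling. Dichotomies of this kind come from \cite{KK,Sch,GGMT}.

\begin{lemma}\label{lem.dichotomy}
Suppose that $A'\subset A$ and $|A'|\geq k/2$. Then either
\begin{equation*}
h_4(A')-h_1(A')\leq(3-\theta/2)\log\kappa,
\end{equation*}
or some $B\subset A'$ has $|B|\geq\kappa^{-1-O(\theta)}k$ and $|4B|\leq\kappa^{O(\theta)}|B|$.
\end{lemma}
\begin{proof}
Let $Y_1,\dots,Y_4$ be independent and uniform on $A'$. Let $Z'$ consist of the elements of $Z$ with at least $\eta k/\kappa$ ordered representations in $A'+A'$. By (\ref{eqn.Z}) we have $Y_1+Y_2\notin Z'$ with probability at most $2\eta+4\eta$. Put
\begin{equation*}
N:=\kappa^{\theta-1}k\textrm{ and }V:=\{y:|Z\cap(y-Z)|\geq N\},
\end{equation*}
so that $|V|\leq|Z|^2/N\leq\kappa^{3-\theta}k$. If $\sum_iY_i\notin V$ with probability at most $25\eta$, then our bound for $|4A|$ gives
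\begin{equation*}
h_4(A')\leq\log2+\log(\kappa^{3-\theta}k)+O(\eta\log\kappa),
\end{equation*}
and the first conclusion follows.

Otherwise, with probability at least $\eta$ we have $\sum_iY_i\notin V$ while $Y_1+Y_2$, $Y_3+Y_4$, $Y_1+Y_3$ and $Y_2+Y_4$ all lie in $Z'$. Fix values $z=Y_1+Y_2$ and $z'=Y_3+Y_4$ given which this event still has probability at least $\eta$. Conditionally, $Y_1$ and $Y_3$ are independent and uniform on $B_1:=A'\cap(z-A')$ and $B_2:=A'\cap(z'-A')$, and each of these has at least $\eta\kappa^{-\theta}N$ elements. With probability at least $\eta$ their sum lies in $Z\cap(z+z'-Z)$, which has fewer than $N$ elements. This forces $|B_1|,|B_2|\leq N/\eta$, and the Balog-Szemer\'edi-Gowers theorem with $L=\kappa^{3\theta}$ gives the second conclusion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.first}]
We claim that if $A'\subset A$ has $|A'|\geq3k/4$, then there is a sequence $S$ with
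\begin{equation}\label{eqn.piece}
|S|\leq\kappa^{1-\theta/7}\textrm{ and }|A'\cap(Q'+\langle S\rangle)|\geq\kappa^{-1/30}k.
\end{equation}
Until the second inequality holds, apply Lemmas \ref{lem.dichotomy} and \ref{lem.entropy} to the uncovered part of $A'$ and append the resulting sequence to $S$. In the first case of Lemma \ref{lem.dichotomy} we add at most $\kappa^{1-\theta/6}\log^{O(1)}\kappa$ terms and finish. In the second we add $\kappa^{O(\theta)}$ terms and cover at least $\kappa^{-1-O(\theta)}k$ new elements, so these steps add at most $\kappa^{29/30+O(\theta)}$ terms in all. The claim follows since $\theta$ is small.

Take a maximal $X_0\subset A$ for which the sets $x+Q$, with $x\in X_0$, are disjoint. Then $A\subset X_0+Q'$ and $\log|X_0|\leq\log^{O(1)}\kappa$. Given a non-empty $X'\subset X_0$, let $A'$ be the set of $b\in A$ such that $x+b\in Z$ for at least half of the $x\in X'$. By (\ref{eqn.Z}) we have $|A'|\geq(1-2\eta)k$; let $B$ be the intersection in (\ref{eqn.piece}). At least a third of the $x\in X'$ have $|(x+B)\cap Z|\geq|B|/4$. Among these choose a maximal family for which the sets $(x+B)\cap Z$ are disjoint. It has at most $4\kappa^{31/30}$ members, and the translates of $B-B\subset2Q'+2\langle S\rangle$ by them cover at least a third of $X'$.

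Repeating this $\log^{O(1)}\kappa$ times covers all of $X_0$. We take $X$ to be the union of the families, and $P:=3Q'+2\langle S^*\rangle$, where $S^*$ is the concatenation of the sequences.
\end{proof}

\section{The proof of Theorem \ref{thm.cover}}\label{sec.cover}

We reduce the number of translates by repeated use of the following lemma. Conclusions (\ref{it.closed}) and (\ref{it.connected}) are needed only in \S\ref{sec.volume}.

\begin{lemma}[Iteration lemma]\label{lem.iteration}
Suppose that $A$ is $(\kappa,R)$-bounded, $|A|=k$, $\kappa$ is large, and $A$ is partitioned into $m$ $P$-cells, where $\kappa/2\leq m\leq\kappa^{1.04}$. Then there is a set $S$ of $O(\kappa^{0.94})$ cells and a set $I$ of $r$ isolated cells such that the following hold.
\begin{enumerate}
\item\label{it.cover} $A\subset X+5P+\langle S\rangle$ for some $X\subset A$ with $|X|\leq(m+r)/2$.
\item\label{it.closed} No popular difference joins a cell of $I$ to any other cell.
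\item\label{it.count} $r\leq\kappa+O(\kappa^{0.8})$.
\item\label{it.connected} If $k\geq10\kappa$, then all but $O(|\kappa-r|+\kappa^{0.8})$ cells of $I$ are connected.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\nu:=km^{-0.9}$ and $M:=\lceil m^{0.21}\rceil$. Let $S_0$ be the set of cells with more than $\nu$ elements, so $|S_0|\leq m^{0.9}$. Add each cell to $S_0$ independently with probability $m^{-0.1}$. If the family
\begin{equation*}
\mathcal{G}_i:=\{F\setminus S_0:F\in\F_i^\emptyset\}
\end{equation*}
contains the empty set or $M$ pairwise disjoint sets, then the resulting set contains a member of $\F_i^\emptyset$ with probability at least $1-\exp(-m^{0.01})$. So we may fix $S\supset S_0$ with $2\leq|S|=O(m^{0.9})$ which contains a member of $\F_i^\emptyset$ for every such $i$.

Join distinct cells $i$ and $v$ if $x_i-x_v\in4P+\langle S\rangle$, and let $I$ be the set of cells with no neighbour. These cells are isolated and lie outside $S$. A graph in which every vertex has a neighbour is dominated by at most half of its vertices (two-colour a spanning forest), and this gives (\ref{it.cover}).

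If $i\in I$ then by (\ref{eqn.relation}) the set $S$ contains no member of $\F_i^\emptyset$. Let $W_i$ consist of $i$ and the union of a maximal disjoint subfamily of $\mathcal{G}_i$. It is a transversal of $\F_i^\emptyset$, and
\begin{equation*}
|W_i|\leq2M\textrm{ and }|A(W_i)|\leq2M\nu.
\end{equation*}
Suppose that $a\in A_i$ and $a+g\in A\setminus A_i$. If $b,b+g\in A$, then $a+(b+g)=b+(a+g)$ shows that $b$ or $b+g$ lies in $A(W_i)$. There are at most $4M\nu<k/2$ such $b$, which proves (\ref{it.closed}).

Now take $J\subset I$ with $r':=|J|=\min\{r,\lfloor2\kappa\rfloor\}$. Form a set $X$ by taking from each cell $i\in J$ its least and greatest elements and, if the cell is not connected, two consecutive elements $a_i<a_i+g_i$ with $g_i$ not popular. Then $|X|\leq8\kappa\leq R\kappa$, and $r'$ applications of Lemma \ref{lem.separation} give
\begin{equation}\label{eqn.upper}
|A_J+X_J|\leq\phi_k(\kappa)+16r'M^2\nu=\phi_k(\kappa)+O(m^{0.52}k).
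\end{equation}
Put $A_0:=A\setminus A(J)$. Distinct pairs $\{i,j\}\subset J\cup\{0\}$ contribute disjoint sets to $A_J+X_J$. The pair $\{i,0\}$ contributes at least $|A_0|$ elements. A pair $\{i,j\}\subset J$ contributes a copy of $(A_i+\min A_j)\cup(\max A_i+A_j)$, which has $|A_i|+|A_j|-1$ elements. Summing, we get
\begin{equation}\label{eqn.lower}
|A_J+X_J|\geq\phi_k(r')-k.
\end{equation}
If $r'>\kappa$ then, since $r'\leq k$, (\ref{eqn.phi}) gives $\phi_k(r')-\phi_k(\kappa)\geq k(r'-\kappa)^2/2r'$. Hence $r'\leq\kappa+O(m^{0.76})$. In particular $r'<\lfloor2\kappa\rfloor$, so $J=I$ and (\ref{it.count}) follows.

Finally, suppose that $k\geq10\kappa$ and that $i\in I$ is not connected. Put $u_j:=|(A_j+g_i)\setminus A_j|$, which is positive for $j\in I$. The pair $\{i,0\}$ contributes at least $|A_0|+u_0$ elements. For $j\in I\setminus\{i\}$ the sets
\begin{equation*}
\{a\in A_i:a<a_i\}+\min A_j,\quad\{a_i,a_i+g_i\}+A_j,\quad\{a\in A_i:a>a_i+g_i\}+\max A_j
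\end{equation*}
are disjoint, so $\{i,j\}$ contributes at least $u_j-1$ more elements than we counted. As $g_i$ is not popular, these gains total at least $k/2-\nu-r\geq k/5$. Each pair is considered for at most two values of $i$, so we may add $k/10$ to the right of (\ref{eqn.lower}) for every cell of $I$ which is not connected. Since $|\phi_k(\kappa)-\phi_k(r)|=O(k|\kappa-r|)$, comparison with (\ref{eqn.upper}) gives (\ref{it.connected}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.cover}]
Start from the covering in Proposition \ref{prop.first}. While the number $m$ of translates exceeds $\kappa+C\kappa^{0.8}$, for a large constant $C$, conclusions (\ref{it.cover}) and (\ref{it.count}) of Lemma \ref{lem.iteration} give a new covering in which $m-\kappa$ has fallen by at least a quarter. This stops after $O(\log\kappa)$ steps. Each step replaces $P$ by $5P+\langle S\rangle$ with $|S|=O(\kappa^{0.94})$, so the final progression has dimension $O(\kappa^{1-\theta/8})$ and size at most $\exp(O(\kappa^{1-\theta/8}\log\kappa))|A|$. We may take $c:=\theta/9$.
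\end{proof}

\section{Sharpening Fre{\u\i}man's theorem: the proof of Theorem \ref{thm.freiman}}\label{sec.freiman}

The main point is that a set which cannot be cut is exponentially far from extremal. We first record how to halve a progression.

\begin{lemma}\label{lem.halve}
Suppose that $P\subset\Z$ is a centred progression of dimension $p$. Then $\{y\in\Z:2y\in P\}$ lies in a centred progression in $\Z$ of dimension $p$ and size at most $2^p\size(P)$.
\end{lemma}
\begin{proof}
Write $P=\{\sum_i\lambda_iv_i:|\lambda_i|\leq N_i\}$. If all the $v_i$ are even, halve them. Otherwise suppose that $v_1$ is odd, with $N_1$ maximal subject to this. If $2y=\sum_i\lambda_iv_i$ then
\begin{equation*}
y=\sum_{v_i\textrm{ even}}\lambda_i\frac{v_i}{2}+\sum_{v_i\textrm{ odd},\ i\neq1}\lambda_i\frac{v_i-v_1}{2}+\Big(\frac12\sum_{v_i\textrm{ odd}}\lambda_i\Big)v_1,
\end{equation*}
and the last coefficient is an integer of modulus at most $pN_1$.
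\end{proof}

\begin{proposition}\label{prop.indecomposable}
There is an absolute $c'>0$ with the following property. Suppose that $A\subset\Z$ has $k$ elements and $|A+A|\leq\phi_k(\kappa)$, where $\kappa\leq k$ is large, and that its only free subsets are $\emptyset$ and $A$. Then $A$ lies in a progression of dimension at most $(1-c')\kappa$ and size at most $2^{(1-c')\kappa}k$.
\end{proposition}
\begin{proof}
Use Theorem \ref{thm.cover} to partition $A$ into $m\leq\kappa+O(\kappa^{0.8})$ $P$-cells. If $m\leq\kappa/2$ then $P+\sum_i\{0,x_i\}$ will do, so assume that $m>\kappa/2$. No cell is free, so for each $i$ some relation gives a vector $z^{(i)}\in\Z^m$ of the form $e_{j_1}+e_{j_2}-e_{j_3}-e_{j_4}$ with
\begin{equation*}
z^{(i)}_i\neq0\textrm{ and }\sum_jz^{(i)}_jx_j\in4P.
\end{equation*}
Put $S_0:=\emptyset$. Given $S_{h-1}$, choose a maximal family $\mathcal{M}_h$ of these vectors whose supports outside $S_{h-1}$ are non-empty and pairwise disjoint, and add those supports to $S_{h-1}$ to form $S_h$. Every support not contained in $S_{h-1}$ meets $S_h\setminus S_{h-1}$, so $|S_4|=m$. Let $h\geq1$ be least with $|S_h|\geq100^{h-4}m$, and put $S:=S_{h-1}$ and $q:=|\mathcal{M}_h|$. Then $|S|\leq|S_h|/100$ and $q\geq|S_h|/5$, so
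\begin{equation*}
q\gg\kappa\textrm{ and }|S|\leq q/20.
\end{equation*}
Put $P_1:=4P+2\langle S\rangle$. Lemma \ref{lem.halve}, applied to $2P_1$, gives a centred progression $P_2$ containing $P_1$ and every integer $y$ with $2y\in P_1$. It satisfies
\begin{equation*}
\dim P_2=\dim P+|S|\textrm{ and }\size(2P_2)\leq32^{\dim P}36^{|S|}\size(P).
\end{equation*}
For $z\in\mathcal{M}_h$ the sum $\sum_{j\notin S}z_jx_j$ lies in $P_1$. Up to sign it has one of the following forms, where $y_1,\dots,y_l$ are the points $x_j$ which it involves. We define a progression $T_z$ accordingly.
\begin{equation*}
\begin{array}{l|l}
\textrm{form}&T_z\\ \hline
y_1\textrm{ or }2y_1&\{0\}\\
y_1-y_2\textrm{ or }2y_1-2y_2&\{0,y_1\}\\
y_1+y_2&\{-y_1,0,y_1\}\\
2y_1-y_2&\{0,y_1,2y_1\}\\
y_1+y_2-y_3&\{0,y_1\}+\{0,y_2\}\\
y_1+y_2-2y_3&\{0,y_1\}+\{0,y_3-y_1,2(y_3-y_1)\}\\
y_1+y_2-y_3-y_4&\{0,y_3\}+\{0,y_1-y_3\}+\{0,y_2-y_3\}
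\end{array}
\end{equation*}
In every case $T_z$ contains $0$, has dimension $l-1$ and size at most $\frac34\cdot2^l$, and $y_1,\dots,y_l\in T_z+P_2$. Therefore
\begin{equation*}
A\subset2P_2+\sum_{z\in\mathcal{M}_h}T_z+\sum_{j\notin S_h}\{0,x_j\}.
\end{equation*}
This progression has dimension at most $\dim P+m-q$. As $\frac34\cdot36^{1/20}<0.9$, its size is at most $32^{\dim P}\size(P)2^m0.9^q$. The result follows since $q\gg\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.freiman}]
We show by induction on $k$ that $A$ lies in a progression of dimension at most $\kappa-1$ and size at most $C2^\kappa(k-\kappa+2)$, for an absolute $C\geq1$. Let $\kappa_0\geq3$ be a large constant. For $\kappa\leq\kappa_0$ the claim follows from Proposition \ref{prop.chang}, because $d+1\leq k$ and $\phi_k(d+1)\leq\phi_k(\kappa)$ give $d\leq\kappa-1$; this fixes $C$. If $\kappa>\kappa_0$ and $A$ has no free subset other than $\emptyset$ and $A$, then it follows from Proposition \ref{prop.indecomposable}, since $k\leq\kappa(k-\kappa+2)$.

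In the remaining case $A$ is partitioned into two non-empty free sets. Translate them to sets $B$ and $B'$ with $\max B=0=\min B'$, and let $A':=B\cup B'$, which has $k-1$ elements. The set $B+B'$ contains $B\subset B+B$ and $B'\subset B'+B'$, so by freeness and (\ref{eqn.phi})
\begin{equation*}
|A'+A'|\leq|B+B|+|B+B'|+|B'+B'|-k=|A+A|-k\leq\phi_{k-1}(\kappa-1).
\end{equation*}
By induction $A'$ lies in a progression of dimension at most $\kappa-2$ and size at most $C2^{\kappa-1}(k-\kappa+2)$. Two translates of it cover $A$, and this completes the induction.

For the last assertion we may assume that $k\geq2$. Choose $\kappa\in[2,k]$ with $|A+A|=\phi_k(\kappa)$. Then $K\geq\kappa-\kappa^2/2k\geq\kappa/2$, so $\kappa\leq K+2K^2/k$.
\end{proof}

To see that the theorem is sharp we may assume that $\kappa$ is an integer. Put $l:=k-\kappa+2$ and
\begin{equation*}
A:=\{0,1,\dots,l-1\}\cup\{M,M^2,\dots,M^{\kappa-2}\},
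\end{equation*}
so that $|A+A|=\phi_k(\kappa)$ for large $M$. Suppose that $P\supset A$ is a progression with $|P|$ bounded independently of $M$. After discarding trivial generators we may assume that $P$ has non-zero generators $v_1,\dots,v_p$ and side lengths $N_i\geq2$, and then $\sum_i(N_i-1)<|P|$. Let $P'$ be the image of the box in the quotient of $\Q^p$ by the span of the integer relations $\sum_i\lambda_iv_i=0$ with $|\lambda_i|\leq2N_i$. The natural map $P'\rightarrow P$ is a Fre{\u\i}man isomorphism, so the lifts of $0,\dots,l-1$ are collinear. There are only boundedly many possibilities for $P'$, so for large $M$ the lifts of $0,1,M,\dots,M^{\kappa-2}$ are affinely independent. Thus $p\geq\kappa-1$, and some $\kappa-2$ generators of $P'$ are independent modulo the direction of the line. From each of the $l$ collinear points we may step along any subset of these generators, with suitable signs, without leaving $P'$. The resulting points are distinct, so $|P|\geq2^{\kappa-2}(k-\kappa+2)$.

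\section{Determinants and gluing}\label{sec.det}

Call $A\subset\Z^d$ \emph{universal} if $A-A$ generates $\Z^d$ and every Fre{\u\i}man homomorphism from $A$ to a torsion-free abelian group extends to an affine map on $\Z^d$. Every set of dimension $d$ is Fre{\u\i}man isomorphic to a universal subset of $\Z^d$, which is unique up to affine automorphisms. One obtains it from the free abelian group on $A$ by imposing the relations $a+b=a'+b'$ which hold in $A$, setting one element equal to zero, and factoring out the torsion; see \cite{KL} or \cite[\S5.5]{TV}. For $B\subset\Z^p$ put
\begin{equation*}
\Delta(B):=\max\{|\det(v_1,\dots,v_p)|:v_1,\dots,v_p\in B-B\}.
\end{equation*}
For universal $A\subset\Z^d$ put $w(A):=2^d\Delta(A)$, and define $w$ for other sets by passing to a universal copy. We shall bound $w$, which controls the volume and behaves better under cutting and gluing.

\begin{lemma}\label{lem.volume}
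Suppose that $A\subset\Z^d$ is universal. Then $\vol(A)\leq(d+1)\Delta(A)$.
\end{lemma}
\begin{proof}
Let $v_1,\dots,v_d$ attain $\Delta:=\Delta(A)$, so that they generate a lattice $\Lambda$ of index $\Delta$. By convexity, differences of points of the convex hull of $A$ also have determinants at most $\Delta$ in modulus. It is enough to show that the set $Y$ of points of the hull in a given coset of $\Lambda$ is affinely independent.

If not, take a maximal affinely independent set $y_0,\dots,y_t\in Y$ and a further point $y=\sum_i\lambda_iy_i$ of $Y$, where $\sum_i\lambda_i=1$. Extend the vectors $y_i-y_1$, $i\neq1$, to a basis of $\R^d$ using some of the $v_i$. Its determinant is a multiple of $\Delta$, hence is $\pm\Delta$, so it is a basis of $\Lambda$. Thus the $\lambda_i$ are integers and one of them is negative; relabelling, we may assume that $\lambda_0\leq-1$. Replacing $y_0-y_1$ by $y-y_0$ now multiplies the determinant by $\lambda_0-1\leq-2$, a contradiction.
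\end{proof}

The next lemma says that each relation costs a factor of at most $2$. It is in the spirit of Schinzel's determinant inequality \cite{Schi}.

\begin{lemma}\label{lem.bezout}
Suppose that $A\subset\Z^d$ is universal, $B\subset\Z^p$ lies in no hyperplane, and $\psi:\Z^p\rightarrow\Z^d$ is affine with $A\subset\psi(B)$. Then $d\leq p$ and $w(A)\leq2^p\Delta(B)$.
\end{lemma}
\begin{proof}
Choose a preimage $\tilde a\in B$ of each $a\in A$. Let $V$ be the real span of the differences of these points, and let $V_0$ be the span of the vectors $\tilde a_1+\tilde a_2-\tilde a_3-\tilde a_4$ with $a_1+a_2=a_3+a_4$. The map $a\mapsto\tilde a+V_0$ is a Fre{\u\i}man homomorphism, so $\dim V/V_0\leq d$. The linear part of $\psi$ kills $V_0$ and maps $V\cap\Z^p$ onto $\Z^d$, so its kernel on $V$ is exactly $V_0$.

Let $v_1,\dots,v_d$ attain $\Delta(A)$. Form a basis of $V$ from lifts of the $v_i$ in $(B-B)\cap V$ and at most $p-d$ of the vectors spanning $V_0$. It generates a lattice of index at least $\Delta(A)$ in $V\cap\Z^p$. Extending it by elements of $B-B$, we get a basis of $\R^p$ whose determinant is at least $\Delta(A)$ in modulus. Each vector taken from $V_0$ is a sum of two elements of $B-B$, so by multilinearity $\Delta(A)\leq2^{p-d}\Delta(B)$.
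\end{proof}

In particular, taking $B$ to be a universal copy of $A_J$, we have
\begin{equation}\label{eqn.monotone}
w(A)\leq w(A_J)\textrm{ for every set $J$ of cells.}
\end{equation}

\begin{lemma}\label{lem.cellbound}
Suppose that a universal set $A$ is partitioned into $m$ $P$-cells, where $\dim P=p$. Suppose, further, that $H$ and $S$ are disjoint sets of cells, and that for each $i\in H$ there is a relation $(i,j_i;u_i,v_i)$ with $j_i,u_i\in S$ and $v_i\notin H$. Then $A$ has dimension at most $m+p$, and
\begin{equation*}
w(A)\leq2^{m-|H|}\left(1+\frac{2|H|}{|S|}\right)^{|S|}(10(m+p))^p\size(P),
\end{equation*}
where the second factor is read as $1$ if $H=S=\emptyset$.
\end{lemma}
\begin{proof}
We may assume that $P$ is the image of the box $\prod_l[-N_l,N_l]$ with every $N_l\geq1$. Consider the affine lattice of integer vectors indexed by the cells outside $H$ whose coordinates sum to $1$; it has rank $m-|H|-1$. In it put $y_i:=e_i$ for $i\notin H$, and $y_i:=e_{v_i}+e_{u_i}-e_{j_i}$ for $i\in H$. By (\ref{eqn.relation}), Lemma \ref{lem.bezout} applies to
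\begin{equation*}
B:=\{(y_i,\lambda):1\leq i\leq m,\ \lambda\in\Z^p\textrm{ and }|\lambda_l|\leq5N_l\textrm{ for all }l\},
\end{equation*}
with the map sending $e_i$ to $x_i$ and the basis of $\Z^p$ to the generators of $P$.

Take a determinant whose rows lie in $B-B$, omitting one of the first $m-|H|$ coordinates. Expanding along the last $p$ columns bounds it by $(m+p)^p5^p\size(P)$ times a determinant with rows of the form $y_i-y_{i'}$. As a function of $i$, the $t$-th coordinate of $y_i$ is the indicator of the class $\{t\}\cup\{i\in H:v_i=t\}$, plus $d_t$ signed indicators of single elements of $H$. Here $d_t=0$ unless $t\in S$, and $\sum_td_t=2|H|$. Expand each column accordingly. By the inequality of the means we get at most $(1+2|H|/|S|)^{|S|}$ determinants. In each non-zero one, column operations make the underlying sets disjoint. After changing the signs of columns, every row then has at most one entry $1$, at most one entry $-1$, and no other non-zero entries. Such a determinant has modulus at most $1$, and the result follows.
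\end{proof}

We now adapt the gluing of \S\ref{sec.freiman} so that it preserves the largest determinant.

\begin{lemma}[Gluing lemma]\label{lem.glue}
Suppose that $A\subset\Z^d$ is universal and $C_1,\dots,C_s$ are disjoint non-empty free subsets, where $s\geq2$ and $2s>d$. Then there are $i\neq j$, $a\in C_i$ and $b\in C_j$ such that the quotient map $\pi:\Z^d\rightarrow\Z^d/\Z(a-b)\cong\Z^{d-1}$ identifies no two points of $A$ other than $a$ and $b$, the set $\pi(A)$ is universal, and $w(A)\leq2w(\pi(A))$. Moreover:
\begin{enumerate}
\item\label{gl.sum} if $a,b\in X\subset A$, then $|\pi(A)+\pi(X)|\leq|A+X|-|A|$;
\item\label{gl.free} $\pi(C_i\cup C_j)$ is free, as is the image of any free set disjoint from $C_i\cup C_j$;
\item\label{gl.conn} images of connected sets are connected.
\end{enumerate}
\end{lemma}
\begin{proof}
The indicator of $C_i$ extends to an affine map $\Z^d\rightarrow\Z$ with non-zero linear part $\chi_i$. Let $v_1,\dots,v_d$ attain $\Delta(A)$. We may assume that $v_1\in C_i-C_j$ for some $i\neq j$. Indeed, if no $v_l$ is of this kind, then each is killed by all but at most one of the $\chi_i$. As $d<2s$, some $\chi_i$ then kills all the $v_l$ but one, say $v_1$. So $\det(\cdot,v_2,\dots,v_d)$ is a multiple of $\chi_i$, and we may replace $v_1$ by an element of $C_i-C_j$.

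Let $\xi:=\pm\det(\cdot,v_2,\dots,v_d)$, with the sign chosen so that $\xi(v_1)>0$. Take a translation invariant total order on $\Z^d$ in which $\xi$ is non-decreasing, and put $a:=\max C_i$ and $b:=\min C_j$. The vector $a-b$ is primitive, since $\chi_i(a-b)=1$. If $a',b'\in A$ and $a'-b'$ is a positive multiple of $a-b$, then applying $\chi_i$ and $\chi_j$ shows that $a'\in C_i$, $b'\in C_j$ and $a'-b'=a-b$, whence $a'=a$ and $b'=b$. A Fre{\u\i}man homomorphism on $\pi(A)$ pulls back to one on $A$ whose affine extension factors through $\pi$, so $\pi(A)$ is universal. Also
\begin{equation*}
\Delta(\pi(A))\geq|\det(\pi(v_2),\dots,\pi(v_d))|=\xi(a-b)\geq\xi(v_1)=\Delta(A),
\end{equation*}
so $w(A)\leq2w(\pi(A))$.

For (\ref{gl.sum}), the $|A|$ pairs $\{y+a,y+b\}$ with $y\in A$ form a forest on $A+X$, and $\pi$ identifies the ends of each. For (\ref{gl.free}), the relevant affine maps agree at $a$ and $b$, so they factor through $\pi$. For (\ref{gl.conn}), if $g\neq0$ then distinct pairs $(y,y+g)\in A^2$ have distinct images, so popular differences remain popular.
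\end{proof}

\section{Fre{\u\i}man's volume conjecture: the proof of Theorem \ref{thm.volume}}\label{sec.volume}

There is no analogue of Proposition \ref{prop.indecomposable} for volumes, since Fre{\u\i}man's extremal examples are one-dimensional. We must therefore create free sets by separating cells, and pay for doing so. The cost turns out to be essentially proportional to the number of elements moved, and we arrange that after the first step no element is paid for twice. To keep track of this, call a subset of $A$ \emph{settled} if it is a disjoint union of free connected sets.

We assume, as we may, that $\delta\leq1/2$. Implied constants in this section may depend on $\delta$.

\begin{proposition}\label{prop.round}
Suppose that $A$ is $(\kappa,2R)$-bounded, $|A|=k$, $\kappa\leq(1-\delta)k$, $\kappa$ is large in terms of $\delta$, and $D\subset A$ is settled. Then either $w(A)\leq2^\kappa k$, or there are an integer $\gamma\geq0$, a real $0\leq\lambda=O(1)$, and a $(\kappa',2R)$-bounded set $A'$ with a settled subset $D'$, such that
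\begin{equation*}
|A'|=k-\gamma,\quad w(A)\leq2^\gamma w(A')\quad\textrm{and}\quad\kappa'=\kappa-\gamma+\lambda\leq\kappa^{1-c/5}.
\end{equation*}
If $k\geq10\kappa$ then in the second case we may also arrange that
\begin{equation}\label{eqn.cost}
|A'\setminus D'|\leq|A\setminus D|\textrm{ and }\lambda=O\left(\frac{|A\setminus D|-|A'\setminus D'|}{k}+\frac{1}{\log\kappa}\right).
\end{equation}
\end{proposition}
\begin{proof}
We may assume that $A$ is universal and that $w(A)>2^\kappa k$. If $k<10\kappa$ we replace $D$ by the empty set.

\emph{Step 1: good cells.} Put $E:=\kappa^{1-c/2}$, and use Theorem \ref{thm.cover} to partition $A$ into $m\leq\kappa+O(\kappa^{0.8})$ $P$-cells. By Lemma \ref{lem.cellbound} with $H=S=\emptyset$ we have $m>\kappa-E$. So Lemma \ref{lem.iteration} applies, and the same argument for the covering in its conclusion (\ref{it.cover}) gives $(m+r)/2>\kappa-E$. Hence $r=\kappa+O(E)$.

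If $k\geq10\kappa$ call the connected cells of $I$ \emph{good}; otherwise call all cells of $I$ good. The remaining cells are \emph{bad}. There are $\kappa+O(E)$ good cells and $O(E)$ bad cells. By Lemma \ref{lem.iteration}(\ref{it.closed}) and Lemma \ref{lem.free}, a good cell which meets $D$ is one of the free connected sets making up $D$. Let $J_0$ be the set of these cells and $L_1$ the set of other good cells. List the cardinalities of the cells of $L_1$ as $n_1\geq n_2\geq\cdots$, continuing with zeros. Since $\sum_jn_j\leq k$, comparison with the harmonic series gives an integer $h_*$ with
\begin{equation}\label{eqn.hstar}
\kappa^{1-c/3}\leq h_*\leq\kappa^{1-c/4}\textrm{ and }h_*n_{h_*}=O(k/\log\kappa).
\end{equation}

\emph{Step 2: choosing cells to separate.} Let $\rho>0$ be a small absolute constant and $M:=\lceil5\rho^{-2}\rceil$. Suppose that $L_t\subset L_1$ has been defined, and that $h=h_t:=|L_t|$ is at least $h_*/\rho$. For $i\in L_t$ write $\F_i$ for $\F_i^{J'}$, where $J'$ is the set of good cells outside $L_t$. We shall find $J_t\subset L_t$ with $|J_t|\geq h/2$, and for each $i\in J_t$ a transversal $W_i\subset L_t$ of $\F_i$ containing $i$, such that
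\begin{equation}\label{eqn.W}
|A(W_i)|=O(n_{\lceil\rho h\rceil})\textrm{ and each cell lies in $O(1)$ of the sets $W_i$.}
\end{equation}

Say that a set of cells \emph{resolves} $i\in L_t$ if it contains a member of $\F_i$. We claim that no set $S$ of at most $6\rho h$ cells resolves more than $h/10$ cells. If one did, then at least $h/20$ cells $i\in L_t\setminus S$ would have a relation $(i,j_i;u_i,v_i)$ with $j_i,u_i\in S$ and $v_i\neq i$. Mark each of these cells independently with probability $1/2$, and let $H$ be the set of marked $i$ for which $v_i$ is not marked. For some outcome $h/80\leq|H|\leq h$. As $\rho$ is small we have $(1+1/(3\rho))^{6\rho h}\leq2^{h/160}$, so Lemma \ref{lem.cellbound} gives the contradiction
\begin{equation*}
w(A)\leq2^{\kappa-h/160+O(\kappa^{1-c}\log\kappa)}k\leq2^\kappa k.
\end{equation*}

It follows that if $S$ contains the bad cells and $|S|\leq4\rho h$, then for all but at most $h/8$ cells $i\in L_t$ the family $\F_i$ has a transversal in $L_t\setminus S$ with at most $2M$ members. Indeed, if $i$ is an exception then $\{F\setminus S:F\in\F_i\}$ contains the empty set or $M$ disjoint sets. Adding each cell of $L_t$ to $S$ independently with probability $\rho$ therefore resolves $i$ with probability at least $0.99$. By Markov's inequality, some outcome adds at most $2\rho h$ cells and resolves at least four fifths of the exceptions, and the claim then bounds their number by $h/8$.

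We use this twice. Let $S_0$ consist of the bad cells and the $\lfloor\rho h\rfloor$ largest cells of $L_t$, so $|S_0|\leq2\rho h$. For $l=0,1$ choose transversals $W_i^l\subset L_t\setminus S_l$ as above, and form $S_{l+1}$ by adding to $S_l$ the cells lying in more than $2M/\rho$ of them. At most $\rho h$ cells are added each time. Let $J_t$ be the set of $i\in L_t\setminus S_0$ for which both transversals exist and which $S_2$ does not resolve. Then $|J_t|\geq(1-\rho-1/4-1/10)h\geq h/2$. For $i\in J_t$ put
\begin{equation*}
W_i:=\{i\}\cup(W_i^0\setminus S_1)\cup(W_i^1\setminus S_2).
\end{equation*}
A member of $\F_i$ missing $W_i$ would have one element in $S_1$ and the other in $S_2\setminus S_1$, so that $S_2$ would resolve $i$. Thus $W_i$ is a transversal. It is disjoint from $S_0$, and (\ref{eqn.W}) follows.

Put $L_{t+1}:=L_t\setminus J_t$ and continue until we reach $\tau\geq0$ with $h_{\tau+1}<h_*/\rho$. Let
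\begin{equation*}
J:=J_0\cup\dots\cup J_\tau\textrm{ and }\mu:=|A(J_1\cup\dots\cup J_\tau)|.
\end{equation*}

\emph{Step 3: the cost of separation.} The cells of $J_0$ are free, so $A_{J_0}$ is Fre{\u\i}man isomorphic to $A$. Separate the cells of $J_1,\dots,J_\tau$ in turn. By Lemma \ref{lem.separation} and (\ref{eqn.W}), for every $X\subset A$ we have
\begin{equation}\label{eqn.loss}
|A_J+X_J|\leq|A+X|+O\Big(\sum_{t=1}^\tau n_{\lceil\rho h_t\rceil}|X\cap A(L_t)|\Big).
\end{equation}
The intervals $(\rho h_t/2,\rho h_t]$ are disjoint and $\rho h_t\geq h_*$ for $t\leq\tau$, so by (\ref{eqn.hstar})
\begin{equation}\label{eqn.mass}
\sum_{t=1}^\tau h_tn_{\lceil\rho h_t\rceil}\ll\sum_j\min\{n_j,n_{h_*}\}\leq\mu+h_{\tau+1}n_{h_*}\ll\mu+\frac{k}{\log\kappa}.
\end{equation}
In particular, if $|X|\leq2R\kappa$ then the error term in (\ref{eqn.loss}) is $O(\kappa k/h_*)=O(\kappa^{c/3}k)$. Since $k-\kappa\geq\delta k$, (\ref{eqn.phi}) shows that $A_J$ is $(\kappa+\sqrt\kappa,R)$-bounded. Applying Theorem \ref{thm.cover} and Lemma \ref{lem.cellbound} to a universal copy, we find that $A_J$ has dimension at most $\kappa+O(E)$.

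\emph{Step 4: gluing.} Pass to this universal copy, in which the cells of $J$ are free. We maintain a collection of disjoint free sets, initially empty. In phase $t$, for $t=0,\dots,\tau$, we add the images of the cells of $J_t$ to the collection, and then apply Lemma \ref{lem.glue} to it for as long as its hypothesis holds. Each time, we replace the two sets involved by the image of their union; freeness is maintained by Lemma \ref{lem.glue}(\ref{gl.free}). Let $\gamma$ be the total number of gluings and $A'$ the final set. Then $|A'|=k-\gamma$, and by (\ref{eqn.monotone}) we have $w(A)\leq2^\gamma w(A')$.

A gluing reduces both the dimension $d$ and the number $s$ of sets in the collection by one. At the end of phase $t$ we therefore have either $s\leq1$ or
\begin{equation*}
s\leq d-s\leq\kappa+O(E)-|J_0\cup\dots\cup J_t|\leq h_{t+1}+O(E).
\end{equation*}
Hence $\gamma=\kappa+O(h_*)$, and for $1\leq t\leq\tau$ there are $O(h_t)$ gluings in phases $t,\dots,\tau$. Only these gluings can involve points of $A(L_t)$.

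Now take $X'\subset A'$ with $|X'|\leq2R(|\kappa-\gamma|+h_*)=O(h_*)$. Let $X\subset A$ consist of one preimage of each point of $X'$ and, for every gluing, one preimage of each of the two points glued. Then $|X|\leq|X'|+2\gamma\leq2R\kappa$, and $|X\cap A(L_t)|=O(h_t)$ for $1\leq t\leq\tau$. By Lemma \ref{lem.glue}(\ref{gl.sum}), (\ref{eqn.loss}), (\ref{eqn.mass}) and (\ref{eqn.phi}),
\begin{align*}
|A'+X'|&\leq\phi_k(\kappa)-\sum_{l=0}^{\gamma-1}(k-l)+O(\mu+k/\log\kappa)\\
&=\phi_{k-\gamma}(\kappa-\gamma)+O(\mu+k/\log\kappa)\leq\phi_{k-\gamma}(\kappa-\gamma+\lambda),
\end{align*}
where $\lambda$ is a suitable constant multiple of $\mu/k+1/\log\kappa$; the last step uses $k-\kappa\geq\delta k$. Put $\kappa':=\kappa-\gamma+\lambda$. As $\lambda=O(1)$, we have $\kappa'\leq|\kappa-\gamma|+h_*\leq\kappa^{1-c/5}$ and $\kappa'\leq k-\gamma$. Taking $X'$ to be a single point shows that $\kappa'\geq1$. Thus $A'$ is $(\kappa',2R)$-bounded.

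If $k<10\kappa$ put $D':=\emptyset$. Otherwise let $D'$ be the image of $D\cup A(J)$. Free subsets of $A$ remain free in $A_J$. By Lemma \ref{lem.iteration}(\ref{it.closed}), separation moves any two points with a popular difference by the same vector, so connected sets remain connected. By Lemma \ref{lem.glue}(\ref{gl.free}) and (\ref{gl.conn}), and because two glued sets share a point, $D'$ is settled. Finally $|A'\setminus D'|=|A\setminus D|-\mu$, which gives (\ref{eqn.cost}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.volume}]
Start with $A^{(0)}:=A$, $D^{(0)}:=\emptyset$ and $\kappa_0:=\kappa$. Apply Proposition \ref{prop.round} repeatedly, producing sets $A^{(i)}\supset D^{(i)}$ with $k_i:=|A^{(i)}|$ and $\kappa_{i+1}=\kappa_i-\gamma_i+\lambda_i$. After any step
\begin{equation*}
k_{i+1}\geq k_i-\kappa_i-\lambda_i\geq\delta\kappa_i/2\geq10\kappa_{i+1},
\end{equation*}
so the hypotheses persist, and (\ref{eqn.cost}) applies from the second step onwards. We stop at the first $l$ for which either $w(A^{(l)})\leq2^{\kappa_l}k_l$, or $\kappa_l$ is too small for the proposition to apply. In the latter case $A^{(l)}$ has bounded doubling by (\ref{eqn.diff}). By Proposition \ref{prop.chang} its universal copy is then a single cell for a centred progression of dimension $O(1)$ and size $O(k_l)$, so $w(A^{(l)})=O(k_l)$ by Lemma \ref{lem.cellbound}. In either case
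\begin{equation*}
w(A)\ll2^{\gamma_0+\dots+\gamma_{l-1}+\kappa_l}k=2^{\kappa+\lambda_0+\dots+\lambda_{l-1}}k.
\end{equation*}
Since $\kappa_{i+1}\leq\kappa_i^{1-c/5}$, we have $\sum_{i<l}1/\log\kappa_i=O(1)$. Since $\gamma_i\leq2\kappa_i$, we also have $k_i\geq k_1-4\kappa_1\geq k_1/2$ for $1\leq i\leq l$. The remaining terms in (\ref{eqn.cost}) therefore telescope, and $\sum_{i<l}\lambda_i=O(1)$. So $w(A)=O(2^\kappa k)$, and Lemma \ref{lem.volume} gives
\begin{equation*}
\vol(A)\leq(d+1)2^{-d}w(A)=O(d\,2^{\kappa-d}k).\qedhere
\end{equation*}
\end{proof}

\begin{thebibliography}{GGMT25}

\bibitem[CDM24]{CDM} M.~Campos, G.~Dahia and J.~P. Marciano. On the independence number of sparser random Cayley graphs. arXiv:2406.09361.

\bibitem[Cha02]{Cha} M.-C. Chang. A polynomial bound in Freiman's theorem. \emph{Duke Math. J.} 113 (2002), 399--419.

\bibitem[EZ12]{EZ} C.~Even-Zohar. On sums of generating sets in $\Z_2^n$. \emph{Combin. Probab. Comput.} 21 (2012), 916--941.

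\bibitem[Fre14]{Fre} G.~A. Freiman. On the additive volume of sets of integers. arXiv:1412.5082.

\bibitem[FS16]{FS} G.~A. Freiman and O.~Serra. On doubling and volume: chains. arXiv:1608.04916.

\bibitem[FSS18]{FSS} G.~A. Freiman, O.~Serra and C.~Spiegel. Additive volume of sets contained in few arithmetic progressions. arXiv:1808.08455.

\bibitem[GGMT25]{GGMT} W.~T. Gowers, B.~Green, F.~Manners and T.~Tao. On a conjecture of Marton. \emph{Ann. of Math.} 201 (2025), 515--549.

\bibitem[GT06]{GT06} B.~Green and T.~Tao. Compressions, convex geometry and the Freiman-Bilu theorem. \emph{Q. J. Math.} 57 (2006), 495--504.

\bibitem[GT09]{GT09} B.~Green and T.~Tao. Freiman's theorem in finite fields via extremal set theory. \emph{Combin. Probab. Comput.} 18 (2009), 335--355.

\bibitem[HNP08]{HNP} C.~Haase, B.~Nill and S.~Payne. Cayley decompositions of lattice polytopes and upper bounds for $h^*$-polynomials. arXiv:0804.3667.

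\bibitem[Jin05]{Jin} R.~Jin. Characterizing the structure of $A$ when the ratio $|2A|/|A|$ is bounded by $3+\epsilon$. arXiv:math/0504186.

\bibitem[JM23]{JM} Y.~Jing and A.~Mudgal. Kemperman's inequality and Freiman's lemma via few translates. arXiv:2307.03066.

\bibitem[KK10]{KK} N.~H. Katz and P.~Koester. On additive doubling and energy. \emph{SIAM J. Discrete Math.} 24 (2010), 1684--1693.

\bibitem[KL00]{KL} S.~V. Konyagin and V.~F. Lev. Combinatorics and linear algebra of Freiman's isomorphism. \emph{Mathematika} 47 (2000), 39--51.

\bibitem[Kon08]{Kon} S.~V. Konyagin. On the Freiman theorem in finite fields. \emph{Math. Notes} 84 (2008), 435--438.

\bibitem[KV83]{KV} V.~A. Kaimanovich and A.~M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.} 11 (1983), 457--490.

\bibitem[PRS26]{PRS} J.~Polcyn, C.~Reiher and T.~Schoen. The last Schoen theorem. arXiv:2612.02101.

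\bibitem[Rag25]{Rag} R.~Raghavan. Improved bounds for the Freiman-Ruzsa theorem. arXiv:2512.11217.

\bibitem[San08]{San08} T.~Sanders. Appendix to `Roth's theorem on progressions revisited' by J.~Bourgain. \emph{J. Anal. Math.} 104 (2008), 193--206.

\bibitem[San12]{San12} T.~Sanders. On the Bogolyubov-Ruzsa lemma. \emph{Anal. PDE} 5 (2012), 627--655.

\bibitem[Sch78]{Schi} A.~Schinzel. An inequality for determinants with real entries. \emph{Colloq. Math.} 38 (1978), 319--321.

\bibitem[Sch11]{Sch} T.~Schoen. Near optimal bounds in Freiman's theorem. \emph{Duke Math. J.} 158 (2011), 1--12.

\bibitem[TV06]{TV} T.~Tao and V.~H. Vu. \emph{Additive combinatorics}. Cambridge University Press, 2006.

\end{thebibliography}

\end{document}
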